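\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title[Partially hyperbolic sets of $C^r$ generic diffeomorphisms]
{Partially hyperbolic sets with positive volume for $C^r$ generic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $2\le r\le\infty$. We show that a $C^r$ generic diffeomorphism has no proper partially hyperbolic set that contains the strong stable and strong unstable manifolds of all its points. This holds among all diffeomorphisms, among volume preserving ones and among symplectic ones, with no assumption on the center bundle.

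It follows that for a $C^r$ generic conservative diffeomorphism every partially hyperbolic set has zero volume or is the whole manifold. This was known in the $C^1$ topology, and for one-dimensional center. In the symplectic case the same alternative holds for every compact invariant set with a dominated splitting.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d$, let $m$ be a smooth volume on $M$, and let $r\in\{2,3,\dots,\infty\}$. We write $\mathcal D$ for any one of three groups, with the $C^r$ topology: $\Diff^r(M)$, the subgroup preserving $m$, or the subgroup preserving a symplectic form. A compact $f$-invariant set $\Lambda$ is {\it partially hyperbolic} if there are a continuous invariant splitting $T_\Lambda M=E^s\oplus E^c\oplus E^u$ into bundles of constant dimension, with $E^s$ and $E^u$ nontrivial, and a Riemannian metric for which
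\[
\|Df v^s\|<1<\|Df v^u\|,\qquad \|Df v^s\|<\|Df v^c\|<\|Df v^u\|
\]
whenever $v^*\in E^*_x$ are unit vectors. Each $x\in\Lambda$ then has strong manifolds $W^s(x)$ and $W^u(x)$. The set $\Lambda$ is {\it bisaturated} if it contains $W^s(x)$ and $W^u(x)$ for every $x\in\Lambda$, and it is {\it proper} if $\Lambda\ne\emptyset,M$.

Can a proper partially hyperbolic set have positive volume? In the hyperbolic case the answer depends on smoothness. Bowen \cite{Bo} built a $C^1$ horseshoe of positive volume, whereas a conservative $C^2$ diffeomorphism with a hyperbolic set of positive volume is Anosov \cite{BV,X}; see also \cite{AP}. With a center bundle there are smooth examples, such as the product of an Anosov map with a map close to the identity that has an invariant disc. So the question is whether this can happen generically. Zhang \cite{Z} proved that a partially hyperbolic set which is the support of an absolutely continuous invariant probability is bisaturated. The problem is therefore to destroy proper bisaturated sets by small perturbations.

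Two cases have been settled. J.~Rodriguez Hertz \cite{RH1} showed that a $C^r$ generic conservative diffeomorphism has no proper partially hyperbolic set of positive volume with $\dim E^c=1$. Avila, Crovisier and Wilkinson \cite{ACW} excluded proper bisaturated sets of any center dimension in the $C^1$ topology, by extending the accessibility theorem of Dolgopyat and Wilkinson \cite{DW} to invariant sets. To our knowledge the case $r\ge2$, $\dim E^c\ge2$ has remained open. We prove the general statement.

\begin{thmA}
There is a residual set $\mathcal R\subset\mathcal D$ such that no $f\in\mathcal R$ has a proper bisaturated partially hyperbolic set.
\end{thmA}

No center bunching or dynamical coherence is assumed. Feng and Zhu have announced the $C^r$ density of stable accessibility (see \cite[\S1.1]{RH2}). That result would give Theorem A for subsets of a manifold on which $f$ is globally partially hyperbolic, with the global splitting. We know it only through \cite{RH2} and do not use it. In Theorem A nothing is assumed about $f$ away from the invariant set, and the strong manifolds need not extend to foliations of a neighborhood.

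\begin{corB}
Let $f\in\mathcal R$ and let $\Lambda$ be a proper partially hyperbolic set of $f$. Then $\mu(\Lambda)=0$ for every invariant probability $\mu\ll m$. In particular, for a $C^r$ generic volume preserving diffeomorphism, every partially hyperbolic set has zero volume or equals $M$.
\end{corB}

For symplectic maps domination implies partial hyperbolicity, so the hypothesis can be weakened.

\begin{corC}
For a $C^r$ generic symplectic diffeomorphism, every compact invariant set with a nontrivial dominated splitting has zero volume or equals $M$.
\end{corC}

Abdenur, Bonatti and D\'iaz \cite{ABD} proved that, $C^1$ generically, a partially hyperbolic homoclinic class with nonempty interior is the whole manifold. Theorem A gives this in every $C^r$ topology.

\begin{corD}
Let $f\in\mathcal R$. A partially hyperbolic set that is contained in the nonwandering set and has nonempty interior equals $M$.
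\end{corD}

The idea of the proof is as follows. A proper compact set has a point $x$ which is touched by a ball in the complement. Take $y$ in that ball, close to $x$. After a random perturbation, we run random paths along unstable and stable plaques from $x$ and from $y$, and we show that the two sets of endpoints meet. This leads back into the ball along strong manifolds, which is absurd for a bisaturated set.

Holonomies are only H\"older continuous, and the exponent deteriorates with each leg of a path. They distort volume by a bounded factor, however. So we show that the endpoint distributions have densities that are close in $L^2$, with an exponent that does not depend on the number of legs. The use of $L^2$ bounds to obtain absolute continuity for typical perturbations is in the spirit of Tsujii \cite{T}. Our perturbation, a composition of independent local translations at all dyadic scales, is similar to the one used by Tang and Li \cite{TL} in the $C^1$ topology.

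\section{Unstable discs near a partially hyperbolic set}

Let $\Lambda$ be a proper partially hyperbolic set of a diffeomorphism $f_0$, with $u=\dim E^u$ and $s=\dim E^s$. Fix an adapted metric \cite{G}, extend the bundles continuously to a neighborhood of $\Lambda$, and take thin closed cone fields $\mathcal C^u$ and $\mathcal C^{cs}$ around $E^u$ and $E^s\oplus E^c$. By domination and uniform continuity we can find
\begin{itemize}
\item compact neighborhoods $N_0\subset N\subset N'\neq M$ of $\Lambda$,
\item an open neighborhood $\mathcal V$ of $f_0$ in $\Diff^1(M)$,
\item constants $0<\lambda<1$, $L\ge1/\lambda$, and an arbitrarily small $r_0>0$,
\item a continuous function $\sigma:N'\to[1/L,\lambda]$,
\end{itemize}
such that every $g\in\mathcal V$ has the following properties.
\begin{enumerate}
\item[(W1)] The maps $g^{\pm1}$ are $L$-Lipschitz. The $10Lr_0$-neighborhood of $N_0$ lies in $N$, and that of $N$ lies in $N'$.
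\end{enumerate}
If $x$ and $g^{-1}x$ are within $r_0$ of $N$ and $y,y'\in B(x,5r_0)$, then:
\begin{enumerate}
\item[(W2)] $Dg$ maps $\mathcal C^u(g^{-1}y)$ strictly into $\mathcal C^u(y)$, and $\|Dg^{-1}v\|\le\sigma(x)\|v\|$ for $v$ in the image.
\item[(W3)] If $\exp_y^{-1}y'\in\mathcal C^{cs}$, then the same holds for $g^{-1}y,g^{-1}y'$, and
\[
\dist(g^{-1}y,g^{-1}y')\ge\lambda^{-1}\sigma(x)\dist(y,y').
\]
\end{enumerate}
We require the same with time reversed, for cones around $E^s$ and $E^c\oplus E^u$ and a second function in place of $\sigma$. These data are called a {\it window}. Each definition and lemma below about unstable objects has a stable counterpart, obtained by reversing time, and we use both.

For $g\in\mathcal V$ the maximal invariant set in $N_0$ is partially hyperbolic, and its local strong manifolds depend continuously on the point and on $g$ \cite{HPS}. Let $K(g)$ be the union of the compact invariant bisaturated subsets of $N_0$. Then $K(g)$ is compact, invariant and bisaturated, and $g\mapsto K(g)$ is upper semicontinuous. In particular the condition $K(g)=\emptyset$ is $C^1$ open. Theorem A will follow from the next result.

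\begin{theorem}\label{main}
Let $k$ be an integer with $2\le k\le r$, and let $\mathcal G$ be the closure of $\mathcal D$ in $\Diff^k(M)$. Then $K(g)=\emptyset$ for all $g$ in a dense subset of $\mathcal G\cap\mathcal V$.
\end{theorem}

In the rest of this section $f\in\mathcal V$ is a fixed $C^2$ map. A {\it $u$-disc} is a closed intrinsic ball of radius at most $r_0$ in a $u$-dimensional $C^2$ submanifold tangent to $\mathcal C^u$, with curvature at most a large constant $\kappa$. Its volume is denoted by $m_D$.

We recall the standard facts about such discs (see \cite[\S2]{ABV}). They hold uniformly for $g$ that are $C^2$ close to $f$. Local unstable manifolds of points of $K(g)$ are $u$-discs. Suppose that $D$ contains a $u$-disc of radius $\ell$ centered at $z$, that $z,\dots,g^jz\in N$, and that $\varrho\le\min\{r_0,\lambda^{-j}\ell\}$. Then $g^jD$ contains a $u$-disc of radius $\varrho$ centered at $g^jz$. We write $D(z,j,\varrho)\subset D$ for its preimage. The $i$-th iterate of $D(z,j,\varrho)$ lies within $\lambda^{j-i}\varrho$ of $g^iz$. The Jacobians of $g^j$ and of $g^j|_D$ vary by a bounded factor on $D(z,j,\varrho)$.

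\begin{lemma}\label{hit}
Let $D$ be a $u$-disc of radius $2\ell$ and $D'$ the concentric disc of radius $\ell$. For $j\ge0$, $p\in M$ and $\varepsilon>0$, the set
\[
\{z\in D':\ z,\dots,f^jz\in N,\ \dist(f^jz,p)\le\varepsilon\}
\]
has volume at most $C(\varepsilon/\varrho)^u\,m_D(D)$, where $\varrho=\min\{r_0,\lambda^{-j}\ell\}$.
\end{lemma}

\begin{proof}
Choose a maximal family of points $z_l$ of this set for which the sets $D(z_l,j,\varrho/4)$ are disjoint. The sets $D(z_l,j,\varrho/2)$ then cover it. A $u$-disc meets $B(p,\varepsilon)$ in volume $O(\varepsilon^u)$. By bounded distortion, the part of our set in $D(z_l,j,\varrho/2)$ has volume at most $C(\varepsilon/\varrho)^um_D(D(z_l,j,\varrho/4))$. Now sum over $l$.
\end{proof}

Let $P\subset M$ be finite. We write $Z^+(\rho,n)$ for the set of points whose orbit avoids the $\rho$-neighborhood of $P$ until it leaves $N$ or time $n$ is reached. That is, $z\in Z^+(\rho,n)$ if
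\[
\dist(f^iz,P)\ge\rho\quad\text{whenever }1\le i\le n\text{ and }z,\dots,f^iz\in N.
\]
The set $Z^-(\rho,n)$ is defined with $f^{-1}$ in place of $f$.

\begin{lemma}\label{survive}
Given $P$ and $\gamma>0$ there is $\rho_1>0$ such that, for all $\rho\le\rho_1$ and $T_0\ge0$, the following holds with some $c>0$. Let $D$ be a $u$-disc of radius at least $\lambda^{T_0}$ whose center $z\in N$ satisfies $f^iz\in N$ and $\dist(f^iz,P)\ge2\sqrt\rho$ for $1\le i\le T_0$. Then
\[
m_D(D\cap Z^+(\rho,n))\ge c\,e^{-\gamma n}\qquad\text{for all }n.
\]
\end{lemma}

\begin{proof}
Put $\varrho=\sqrt\rho$. Points of $D(z,T_0,\varrho)$ stay at distance at least $\rho$ from $P$ at times $1,\dots,T_0$. So it suffices to treat $u$-discs of radius $\varrho$ centered in $N$. Let $T$ be a large integer, and let $a_l$ be the infimum, over such discs, of the proportion occupied by $Z^+(\rho,lT)$. Thus $a_0=1$.

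Let $D$ be such a disc and $D'$ the concentric disc of half the radius. Call $z\in D'$ bad if, for some $1\le i\le T$, we have $z,\dots,f^iz\in N$ and $\dist(f^iz,P)<\rho+\lambda^{T-i}\varrho$. If $\lambda^{-T}\varrho\le r_0$, Lemma \ref{hit} bounds the proportion of bad points by $C\,\#P\cdot T(\sqrt\rho+\lambda^T)$. This is less than $1/2$ if $T$ is large and then $\rho$ is small.

A good point that leaves $N$ by time $T$ lies in $Z^+(\rho,n)$ for every $n$. For a good point $z$ that stays in $N$, all points of $D(z,T,\varrho)$ are at distance at least $\rho$ from $P$ at times $1,\dots,T$. By bounded distortion, $Z^+(\rho,(l+1)T)$ occupies a proportion at least $a_l/C$ of $D(z,T,\varrho)$. Take a maximal disjoint family of these sets. The corresponding sets $D(z,T,3\varrho)$ cover the good points that stay in $N$, and they have comparable volume.

Hence $a_{l+1}\ge c_1a_l$, where $c_1>0$ does not depend on $T$ or $\rho$. It remains to take $T$ so large that $c_1\ge e^{-\gamma T}$.
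\end{proof}

\section{Finite plaques and shadowing}

We now assume that Theorem \ref{main} fails, so that $K(g)\ne\emptyset$ on a nonempty open subset of the Baire space $\mathcal G\cap\mathcal V$. The contradiction is reached in Section \ref{proofs}. By Fort's theorem \cite{F}, this open set contains a point $f$ at which $K$ is continuous for the Hausdorff distance. We fix this $f$.

Take $p_1\notin N_0$, a point $x_0\in K(f)$ closest to $p_1$, and an interior point $p_0\notin N_0$ of a minimizing geodesic from $p_1$ to $x_0$. Then $x_0$ is the only point of $K(f)$ closest to $p_0$. Therefore
\begin{equation}\label{closest}
\text{as $g\to f$ in $\mathcal G$, the points of $K(g)$ closest to $p_0$ tend to $x_0$.}
\end{equation}

Use exponential coordinates $\RR^s\times\RR^c\times\RR^u$ at $x_0$, adapted to the axes of the cones, with projections $\pi_s$ and $\pi_u$. Since $r_0$ is small, $u$-discs in $B(x_0,5r_0)$ are uniformly Lipschitz graphs over $\RR^u$. Also, for $y,y'$ in this ball,
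\begin{equation}\label{cone}
\exp_y^{-1}y'\in\mathcal C^{cs}\quad\text{or}\quad\dist(y,y')\le C|\pi_uy-\pi_uy'|.
\end{equation}
Let $O$ be a ball around $x_0$ of radius much smaller than $r_0/L$. All our paths will lie in $O$. Put
\[
\theta=\frac{\log(1/\lambda)}{3\log L}\le\frac13,\qquad
n_\varepsilon=\Big\lfloor\frac{\log(1/\varepsilon)}{3\log L}\Big\rfloor .
\]
Thus $L^{n_\varepsilon}\le\varepsilon^{-1/3}$ and $\lambda^{n_\varepsilon}\le C\varepsilon^\theta$. Let $n$ be a large integer, to be chosen later.

\begin{definition}
Let $g\in\mathcal V$. Two points form a {\it $u$-pair of depth $j$} for $g$ if one of them, say $z$, satisfies with the other one $z'$
\[
g^{-i}z\in N,\qquad \dist(g^{-i}z,g^{-i}z')\le r_0\sigma_i(z)\qquad(0\le i\le j),
\]
where $\sigma_i(z)=\sigma(z)\cdots\sigma(g^{-i+1}z)$. We call $z$ the guide. The pair is {\it complete} if $j=n$, or if $g^{-j-1}z$ is within $r_0$ of $M\setminus N$.
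\end{definition}

A point of $K(g)$ and a point of its local unstable manifold form a $u$-pair of every depth. The definition involves only the two orbits, and not the dynamics between them. This will allow us to compare pairs for $f$ with pairs for its perturbations.

\begin{lemma}\label{holder}
Let $\varepsilon$ be small, and let $\{z,z'\}$ and $\{w,w'\}$ be $u$-pairs of depth $n_\varepsilon$ for $g$, with $z,w\in O$ and with either point of each pair as guide. If $\dist(z,w)\le\varepsilon$ and $|\pi_uz'-\pi_uw'|=O(\varepsilon)$, then $\dist(z',w')\le C\varepsilon^\theta$.
\end{lemma}

\begin{proof}
By \eqref{cone} we may assume that $\exp^{-1}_{z'}w'\in\mathcal C^{cs}$. Put $j=n_\varepsilon$. The four backward orbits stay within $3r_0$ of each other for $j$ steps. Let $x$ be the guide with the larger value of $\sigma_j$. By (W3) and the triangle inequality,
\[
\lambda^{-j}\sigma_j(x)\dist(z',w')\le\dist(g^{-j}z',g^{-j}w')\le2r_0\sigma_j(x)+\varepsilon L^j .
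\]
As $\sigma_j(x)\ge L^{-j}$, we get $\dist(z',w')\le2r_0\lambda^j+\varepsilon L^{2j}\le C\varepsilon^\theta$.
\end{proof}

\begin{lemma}\label{shadow}
Let $\{z,z'\}\subset O$ be a complete $u$-pair for $g$, and let $\varepsilon\ge\lambda^n$ be small. If $\dist(z,K(g))<\varepsilon$, then $\dist(z',K(g))<C\varepsilon^\theta$.
\end{lemma}

\begin{proof}
Take $w\in K(g)$ with $\dist(z,w)<\varepsilon$, and let $j$ be the depth of the pair. We have $n\ge n_\varepsilon$. If $j<n_\varepsilon$, then the image of the guide under $g^{-j-1}$ is within $2Lr_0$ of $g^{-j-1}w\in N_0$. By (W1) this contradicts completeness. So $j\ge n_\varepsilon$. Let $w'$ be the point of the local unstable manifold of $w$ with $\pi_uw'=\pi_uz'$. Then $w'\in K(g)$, and Lemma \ref{holder} applies.
\end{proof}

Next we construct complete pairs starting at an arbitrary point of $O$. Cover $N$ by finitely many open sets carrying smooth foliations $\mathcal F_\alpha$, each given by a submersion onto an open subset of $\RR^{d-u}$, with leaves tangent to a strictly thinner cone than $\mathcal C^u$. Since $r_0$ is small, we may assume that each point of $N$ is the center of a $u$-disc of radius $r_0$ in a leaf of some $\mathcal F_\alpha$.

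For $z\in O$ and $g$ that is $C^2$ close to $f$, let $\tau$ be the largest $j\le n$ such that $z,\dots,g^{-j}z\in N$. Let $\alpha$ be the first index that works for $g^{-\tau}z$. The {\it finite plaque} $\Gamma^u_g(z)$ is the $u$-disc of radius $r_0$ centered at $z$ in the leaf of $g^\tau\mathcal F_\alpha$. By (W2),
\begin{equation}\label{contract}
\dist(g^{-i}z,g^{-i}z')\le\sigma_i(z)\dist_{\Gamma^u_g(z)}(z,z')
\end{equation}
for $z'\in\Gamma^u_g(z)$ and $i\le\tau$. So $z$ and $z'$ form a complete $u$-pair for $g$. We take $\kappa$ so large that images of finite plaques under maps $C^2$ close to the identity still satisfy the curvature bound.

For $g=f$ we write $\tau^-(z)$ for $\tau$. For small $a\in\RR^u$, let $U_az$ be the point of $\Gamma^u_f(z)$ with $\pi_uU_az=\pi_uz+a$. Reversing time gives $\tau^+(z)$ and maps $S_b$, $b\in\RR^s$. These maps are Borel, but they need not be continuous.

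\begin{lemma}\label{jac}
There is a Borel partition of $O$ into $O(n)$ pieces such that, on each piece, every $U_a$ is injective and is the restriction of a local diffeomorphism with Jacobian in $[C^{-1},C]$. Here $C$ does not depend on $n$.
\end{lemma}

\begin{proof}
The pieces are the level sets of $(\tau,\alpha)$. On one of them, $U_a$ slides points along the leaves of the single foliation $f^\tau\mathcal F_\alpha$. Two plaques that share a point agree along the relevant segment in $\RR^u$, so $U_a$ is injective there. Its Jacobian in the chart is that of the holonomy between two level sets of $\pi_u$.

Pull back Lebesgue measure on $\RR^{d-u}$ by $f^{-\tau}$ followed by the submersion defining $\mathcal F_\alpha$. This gives a holonomy invariant transverse measure. Its density at a point of the plaque $\Gamma$ is comparable to
\[
|\det Df^{-\tau}|\big/\big|\det (Df^{-\tau}|_{T\Gamma})\big| .
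\]
By bounded distortion, this ratio varies by a bounded factor along $\Gamma$.
\end{proof}

\section{Reference paths}

We fix the following constants, which depend only on $k$, $d$ and the window:
\begin{gather*}
H=k+2,\qquad R=4dH+2,\qquad \chi=\frac{\theta}{8(d+1)H},\qquad E=3\theta^{-2},\\
B=2E\theta^{-4R-1},\qquad A=\frac{B}{\log(1/\lambda)},\qquad\gamma=\frac{\chi}{8RA},
\end{gather*}
and an integer $J>2dB/\chi$. A {\it reference path} is a sequence $q_0,\dots,q_{2R}$ in $K(f)\cap O$ such that $q_{l+1}$ lies on the local unstable manifold of $q_l$ for even $l$, and on its local stable manifold for odd $l$.

\begin{lemma}\label{paths}
There are a point $q_0$ on the local stable manifold of $x_0$, and $J$ reference paths starting at $q_0$ whose points are otherwise all distinct, such that for some $c>0$
\begin{equation}\label{slow}
\dist(f^iq,q')\ge c\,i^{-2}
\end{equation}
for all $i\in\mathbb Z\setminus\{0\}$ and all points $q,q'$ of these paths.
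\end{lemma}

\begin{proof}
We add one point at a time, maintaining \eqref{slow} also for $q=x_0$. Suppose that the new point $z$ is to be chosen in a small disc $D$ in the unstable manifold of an old point $\bar q$, which may be $x_0$. All orbits starting in $D$ stay in $K(f)$. We claim that $m_D$-almost every $z$ will do.

Almost every $z$ lies on none of the old orbits. It is also not periodic, since $D$ contains at most one periodic point. So only large $|i|$ matter, and for these we use the Borel--Cantelli lemma.

The set of $z$ within $i^{-2}$ of a given point $f^iq$ has volume $O(i^{-2})$. For $i>0$, the set of $z$ with $\dist(f^iz,q')\le i^{-2}$ for an old point $q'$ has volume $O(i^{-2})$ by Lemma \ref{hit}. To treat $\dist(f^iz,z)\le\varepsilon:=i^{-2}$, cover $D$ by $O(\varepsilon^{-u})$ discs of radius $\varepsilon$. In each of them, Lemma \ref{hit} bounds the volume of such $z$ by $O(\varepsilon^{2u})$, so the total is $O(i^{-2})$.

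Finally, as $i\to-\infty$, the point $f^iz$ is exponentially close to $f^i\bar q$. So the remaining estimates follow from those already obtained for $\bar q$.
\end{proof}

Let $P$ be the set of the $JR$ points of odd index on these paths. For small $\rho>0$ put
\[
W=\bigcup_{p\in P}B(p,\rho),\qquad Z^\pm=Z^\pm(2\rho,n),\qquad
\ell_{2R}=\rho^E,\qquad\ell_l=\ell_{l+1}^E .
\]
The perturbations will be supported in $W$. Along each reference path put $V_l=B(q_l,\ell_l)$. For small $\rho$ the balls forming $W$ are disjoint, and $V_l\cap W=\emptyset$ for even $l$.

\begin{lemma}\label{round}
Let $\rho$ be small. For each reference path and each even $l<2R$ there are a ball $A_l\subset\RR^u$, a constant $c>0$ and a $C^2$ neighborhood of the identity, all independent of $n$, with the following properties. For all large $n$, all $z\in V_l$ and all $\varphi$ in that neighborhood:
\begin{enumerate}
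\item $U_az$ and $\varphi(U_az)$ lie in $V_{l+1}$ for all $a\in A_l$;
\item the proportion of $a\in A_l$ with $\varphi(U_az)\in Z^+$ is at least $ce^{-\gamma n}$;
\item if $z\in Z^-$ and $a\in A_l$, then $f^{-i}z$ and $f^{-i}U_az$ lie outside $W$ for $1\le i\le\tau^-(z)$.
\end{enumerate}
For odd $l$ the same holds with time reversed, for $S_b$ and a ball $A_l\subset\RR^s$.
\end{lemma}

\begin{proof}
Put $a_*=\pi_uq_{l+1}-\pi_uq_l$. As $q_l\in K(f)$, we have $\tau^-(z)\ge n_{\ell_l}$ when $n$ is large. Lemma \ref{holder} gives
\[
\dist(U_{a_*}z,q_{l+1})\le C\ell_l^\theta=C\ell_{l+1}^{3/\theta}.
\]
Let $A_l$ be the ball around $a_*$ whose radius is a small multiple of $\ell_{l+1}$, and require $\varphi$ to move points by at most $\ell_0$. Then (1) holds.

The set $\{\varphi(U_az):a\in A_l\}$ contains a $u$-disc of radius $c'\ell_{l+1}$ centered at $z_*=\varphi(U_{a_*}z)$. Let $T_0$ be the least integer with $\lambda^{T_0}\le c'\ell_{l+1}$. Then $L^{T_0}\le C\ell_{l+1}^{-1/\theta}$, so the orbit of $z_*$ stays within $\rho$ of that of $q_{l+1}$ for $T_0$ steps. Since $T_0=O(\log(1/\rho))$, estimate \eqref{slow} keeps it at distance at least $2\sqrt{2\rho}$ from $P$ at times $1,\dots,T_0$. Lemma \ref{survive} gives (2).

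For (3), the assertion about $z$ holds by the definition of $Z^-$. Let $i_0$ be the least integer with $r_0\lambda^{i_0}\le\rho$. For $i_0\le i\le\tau^-(z)$, the point $f^{-i}U_az$ is within $\rho$ of $f^{-i}z$, so it lies outside $W$. For $1\le i<i_0$, it is within $L^{i_0}\rho^E\le\rho$ of $f^{-i}q_{l+1}$, and \eqref{slow} applies.
\end{proof}

Let $T_*$ be the least integer with $\lambda^{T_*}\le\ell_0/4$, so that $T_*=O(\log(1/\rho))$. We now fix $\rho$ so small that Lemma \ref{round} holds, that $4\sqrt{2\rho}\le\rho^{1/4}\le\rho_1$ with $\rho_1$ from Lemma \ref{survive} (in both time directions), and that
\begin{equation}\label{start}
\dist(f^{-i}q_0,P)\ge3\rho^{1/8}\qquad(1\le i\le T_*).
\end{equation}

\section{Random perturbations}

Around each $p\in P$ take coordinates centered at $p$ in which the preserved volume or symplectic form, if there is one, is constant. Rescale them so that, in the maximum norm, $B(p,\rho)\supset\{|z|\le5\}$, while the ball $V_l$ centered at $p$ lies in $\{|z|\le1\}$. Choose smooth vector fields $X_\xi$, linear in $\xi\in\RR^d$, supported in $\{|z|<4\}$ and equal to $\xi$ on $\{|z|\le3\}$. In the conservative cases take them divergence free or Hamiltonian.

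Let $t>0$ be small and put $t_j=t2^{-Hj}$ for $j\ge1$. For each $v\in2^{-j}\mathbb Z^d$ with $|v|\le1$, choose $\xi=\xi_{j,v}$ uniformly in $\{|\xi|\le t_j\}$, all choices being independent. Let $h_{j,v}$ be the time-one map of $X_\xi(2^j(z-v))$. It is the translation by $\xi$ on $\{|z-v|\le2\cdot2^{-j}\}$.

Let $h_j$ be the composition of the maps $h_{j,v}$, grouped according to the class of $2^jv$ modulo $8$. Supports within a class are disjoint, so $\|h_j-\mathrm{id}\|_{C^{k+1}}\le Ct2^{-j}$. Hence $h_1\circ\cdots\circ h_j$ converges in $C^k$ to an element of $\mathcal G$. We do this independently for each $p\in P$. The result is a random $\varphi\in\mathcal G$, supported in $W$, with $\|\varphi-\mathrm{id}\|_{C^k}\le Ct$. We put $g=f\circ\varphi$.

Fix $t$ so small that, for every value of the parameters, Lemma \ref{round} applies to $\varphi$, the set $K(g)$ is nonempty, and the following holds.
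\begin{enumerate}
\item[($*$)] If $x\in K(g)$ is closest to $p_0$, then $x\in O$, and its local stable manifold for $g$ contains an $s$-disc of radius $\ell_0/4$ inside $B(q_0,\ell_0/2)$. The center of this disc stays within $\rho$ of the orbit of $q_0$ for $T_*$ iterates of $f^{-1}$.
\end{enumerate}
This is possible by \eqref{closest} and the continuity of local stable manifolds. From now on constants may depend on $\rho$ and $t$, but not on $n$.

Consider one of the balls $B(p,\rho)$. Let $\mathcal B_j$ be the $\sigma$-algebra generated by its parameters at scales smaller in index than $j$. Thus $\mathcal B_1$ is trivial.

\begin{lemma}\label{noise}
Conditionally on $\mathcal B_j$, the following hold.
\begin{enumerate}
\item The $1$-jets of $\varphi$ at two points at distance at least $C2^{-j}$ are independent. The same is true for $\varphi^{-1}$.
\item If $|z|\le1$, the law of $\varphi(z)$ has density at most $Ct_j^{-d}$.
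\item If $|z|,|z'|\le1$, the laws of $\varphi(z)$ and $\varphi(z')$ differ by at most $C|z-z'|/t_j$ in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=\Phi\circ\Psi$ with $\Phi=h_1\circ\cdots\circ h_{j-1}$. The map $\Phi$ is $\mathcal B_j$-measurable and uniformly bi-Lipschitz. Every partial composition of the factors of $\Psi$ moves points by $O(t_j)$. So the $1$-jet of $\Psi^{\pm1}$ at $z$ depends only on parameters $\xi_{i,v}$ with $i\ge j$ and $|v-z|\le5\cdot2^{-j}$. This proves (1).

Let $v$ be a grid point of scale $j$ nearest to $z$, and fix all parameters except $\xi=\xi_{j,v}$. Then $\varphi(z')=\varphi_2(\varphi_1(z')+\xi)$ whenever $|z'-z|\le t_j$, where $\varphi_1,\varphi_2$ are uniformly bi-Lipschitz and do not depend on $\xi$. This gives (2) and (3); note that (3) is trivial if $|z-z'|>t_j$.
\end{proof}

Now fix one reference path. A {\it chain} is a sequence $z_0,\dots,z_{2R}$ with $z_0\in V_0$ such that, for $1\le i\le R$,
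\[
z_{2i-2}\in Z^-,\quad z_{2i-1}=U_az_{2i-2},\quad
\varphi(z_{2i-1})\in Z^+,\quad z_{2i}=S_b\varphi(z_{2i-1})
\]
for some $a\in A_{2i-2}$ and $b\in A_{2i-1}$. By Lemma \ref{round}(1), $z_l\in V_l$. Chains are built from the plaques of $f$, but they are meaningful for $g$.

\begin{lemma}\label{chain}
Consecutive points of a chain form complete $u$-pairs or complete $s$-pairs for $g$.
\end{lemma}

\begin{proof}
Let $z=z_{2i-2}$ and $\tau=\tau^-(z)$. We have $g^{-1}=\varphi^{-1}f^{-1}$. By Lemma \ref{round}(3), the backward orbits of $z$ and $z_{2i-1}$ under $g$ agree with those under $f$ up to time $\tau$. So \eqref{contract} gives a $u$-pair of depth $\tau$. If $\tau<n$, then $g^{-\tau-1}z$ is close to $f^{-\tau-1}z\notin N$. So the pair is complete.

Let $z=\varphi(z_{2i-1})$ and $\tau=\tau^+(z)$. By the stable version of Lemma \ref{round}(3), and since $z_{2i}\notin W$, we have $g^jz_{2i-1}=f^jz$ and $g^jz_{2i}=f^jz_{2i}$ for $1\le j\le\tau+1$. Replacing $z$ by $z_{2i-1}$ as guide changes the product of rates in \eqref{contract} by a factor at most $L$. The distance along the plaque is less than $r_0/L$, so we get a complete $s$-pair.
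\end{proof}

For a finite signed measure $\nu$ on $V_{2i-2}$ define
\[
Q_i\nu=\int_{A_{2i-1}}(S_b)_*\Big[1_{Z^+}\cdot\varphi_*\int_{A_{2i-2}}(U_a)_*(1_{Z^-}\nu)\,da\Big]\,db,
\]
where $da$ and $db$ are normalized Lebesgue measures. The operator $Q_i$ depends only on the parameters in $B(q_{2i-1},\rho)$, so $Q_1,\dots,Q_R$ are independent. The measure
\[
\mu_x=Q_R\cdots Q_1\delta_x
\]
is carried by the endpoints of the chains starting at $x$. By Lemma \ref{round}(2) and its stable version, for every value of the parameters,
\begin{equation}\label{mass}
\mu_x(M)\ge c\,e^{-2R\gamma n}\qquad(x\in V_0\cap Z^-).
\end{equation}

Put $Q_i^j=\EE(Q_i\mid\mathcal B_j)$, $\Delta_i^0=Q_i^1$, and $\Delta_i^j=Q_i^{j+1}-Q_i^j$ for $j\ge1$. We identify absolutely continuous measures with their densities. We write $X\lesssim Y$ for $X\le Cn^CY$, where $C$ is independent of $n$, of the scales and of the points involved.

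\begin{lemma}\label{oper}
The following hold for every $i$.
\begin{enumerate}
\item $\|Q_iG\|_2\lesssim\|G\|_2$ for $G\in L^2$, and $\|Q_i^j\delta_z\|_\infty\lesssim2^{dHj}$.
\item $\EE\|\Delta_i^jG\|_2^2\lesssim2^{-j}\|G\|_2^2$ for every nonrandom $G\in L^2$.
\item If $h$ is a bounded random Borel function independent of the parameters of $Q_i$, then
\[
\sup_z\EE|\langle\Delta_i^j\delta_z,h\rangle|^2\le C2^{-j}\sup_w\EE|h(w)|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{jac}, $(U_a)_*$ and $(S_b)_*$ have norm $O(n)$ on $L^2$ and on $L^\infty$. With Lemma \ref{noise}(2) this gives (1). For $j=0$, items (2) and (3) follow from Jensen's inequality. So let $j\ge1$.

For (2), let $G_1=\int(U_a)_*(1_{Z^-}G)\,da$, and let
\[
G_2(z)=1_{Z^+}(z)\,G_1(\varphi^{-1}z)\,|\det D\varphi^{-1}(z)|,\qquad
Y=\EE(G_2\mid\mathcal B_{j+1})-\EE(G_2\mid\mathcal B_j).
\]
Then $\EE\|Y\|_2^2\lesssim\|G\|_2^2$ and $\Delta_i^jG=\int(S_b)_*Y\,db$. By Lemma \ref{noise}(1), $Y(z)$ and $Y(z')$ are uncorrelated when $\dist(z,z')\ge C2^{-j}$.

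Fix one piece of the partition in Lemma \ref{jac}. Its contribution to $\Delta_i^jG(w)$ is $\int I_b(w)Y(z_b)\,db$. Here $z_b$ is the preimage of $w$ under $S_b$ in that piece, and $I_b$ is a bounded nonrandom Jacobian factor, taken to be zero if there is no preimage. Since $\pi_sz_b=\pi_sw-b$, the integrands at $b$ and $b'$ are uncorrelated unless $|b-b'|\le C2^{-j}$. Therefore
\[
\EE\Big|\int I_b(w)Y(z_b)\,db\Big|^2\le C2^{-j}\int I_b(w)^2\,\EE|Y(z_b)|^2\,db .
\]
Integrate in $w$, change variables, and sum over the $O(n)$ pieces. This proves (2).

For (3), put $\tilde h(w)=1_{Z^+}(w)\int h(S_bw)\,db$, so that $\sup\EE|\tilde h|^2\le\sup\EE|h|^2$. We have
\[
\langle Q_i\delta_z,h\rangle=1_{Z^-}(z)\int\tilde h(\varphi(U_az))\,da .
\]
Condition on $h$. By Lemma \ref{noise}(1), the $j$-th martingale differences of the integrands at $a$ and $a'$ are uncorrelated unless $|a-a'|\le C2^{-j}$. Each has second moment at most $\EE|\tilde h(\varphi(U_az))|^2$. As $h$ and $\varphi(U_az)$ are independent, this is at most $\sup\EE|h|^2$.
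\end{proof}

Let $\eta>0$ be small, and from now on take $n=\lceil A\log(1/\eta)\rceil$. Let $\mathcal P$ be the set of pairs $(x,y)$ of points in $V_0\cap Z^-$ with $\dist(x,y)\le2\eta$ and $\tau^-(x),\tau^-(y)\ge n_{2\eta}$. This set is not random.

\begin{proposition}\label{meet}
Let $\eta$ be small enough and $(x,y)\in\mathcal P$. With probability at least $1-\eta^\chi$, some chain from $x$ and some chain from $y$ have the same endpoint.
\end{proposition}

\begin{proof}
For $\mathbf j=(j_1,\dots,j_R)$ with nonnegative entries put $|\mathbf j|=\sum j_i$ and $F_{\mathbf j}=\Delta_R^{j_R}\cdots\Delta_1^{j_1}\delta_x$. We claim that
\begin{equation}\label{tuple}
\EE\|F_{\mathbf j}\|_2^2\lesssim2^{-|\mathbf j|/2}.
\end{equation}

Let $j_l$ be a smallest entry and put $\nu=\Delta_{l-1}^{j_{l-1}}\cdots\Delta_1^{j_1}\delta_x$. By independence and Lemma \ref{oper}(2),
\[
\EE\|F_{\mathbf j}\|_2^2\lesssim2^{-\sum_{i>l}j_i}\,\EE\|\Delta_l^{j_l}\nu\|_2^2 .
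\]
The density of $\Delta_l^{j_l}\nu$ at $w$ is $\langle\nu,h_w\rangle$, where $h_w(z)$ is the density of $\Delta_l^{j_l}\delta_z$ at $w$. The function $h_w$ depends only on the parameters of $Q_l$, and $|h_w|\lesssim2^{dHj_l}$ by Lemma \ref{oper}(1). Apply Lemma \ref{oper}(3) successively for $i=l-1,\dots,1$. We get
\[
\EE|\langle\nu,h_w\rangle|^2\lesssim2^{2dHj_l-\sum_{i<l}j_i}.
\]
Integrating in $w$ gives $\EE\|F_{\mathbf j}\|_2^2\lesssim2^{(2dH+1)j_l-|\mathbf j|}$. Since $j_l\le|\mathbf j|/R$ and $R=2(2dH+1)$, the claim follows.

By \eqref{tuple}, the series $\sum F_{\mathbf j}$ converges absolutely in $L^2(\mathbb P\times m)$. Its partial sum over $\max j_i<j$ is $Q_R^j\cdots Q_1^j\delta_x$. This is the conditional expectation of $\mu_x$ given all parameters of index less than $j$. By martingale convergence, tested on continuous functions, the sum of the series is $\mu_x$. In the same way the sum over $j_1<j$ is $Q_R\cdots Q_2Q_1^j\delta_x$. Hence for every $j\ge1$,
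\[
\big(\EE\|\mu_x-Q_R\cdots Q_2Q_1^j\delta_x\|_2^2\big)^{1/2}\lesssim2^{-j/4}.
\]
The same holds for $y$.

By Lemma \ref{holder}, $\dist(U_ax,U_ay)\le C\eta^\theta$ for all $a\in A_0$. By Lemma \ref{noise}(3), the measure $Q_1^j(\delta_x-\delta_y)$ has total variation at most $C\eta^\theta2^{Hj}$. Its density is $\lesssim2^{dHj}$, so its squared $L^2$ norm is $\lesssim\eta^\theta2^{(d+1)Hj}$. By Lemma \ref{oper}(1), this bound persists after applying $Q_R\cdots Q_2$. Choose $j$ with $2^{(d+1)Hj}$ comparable to $\eta^{-\theta/2}$. Then
\[
\EE\|\mu_x-\mu_y\|_2^2\lesssim2^{-j/2}+\eta^{\theta/2}\lesssim\eta^{2\chi}.
\]

If the two sets of endpoints are disjoint, then $\mu_x$ and $\mu_y$ are mutually singular; the sets are analytic, hence measurable. In that case \eqref{mass} and the choice of $\gamma$ give
\[
\|\mu_x-\mu_y\|_2^2\ge\|\mu_x\|_2^2\ge c\,e^{-4R\gamma n}\ge c'\eta^{\chi/2}.
\]
By Markov's inequality this has probability at most $Cn^C\eta^{3\chi/2}$. Since $n=O(\log(1/\eta))$, this is less than $\eta^\chi$ for small $\eta$.
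\end{proof}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
We keep the assumption that the theorem fails, and take $\eta$ small. Put $\delta=\eta^B$, so that $\lambda^n\le\delta$.

{\it Step 1. Choice of the perturbation.} Choose a subset $\mathcal P_0\subset\mathcal P$ with $O(\delta^{-2d})$ elements such that each pair in $\mathcal P$ is, in both coordinates, at distance less than $\delta$ from a pair in $\mathcal P_0$. The $J$ reference paths use disjoint sets of parameters. So for a given pair, the conclusion of Proposition \ref{meet} fails for all $J$ paths with probability at most $\eta^{J\chi}$. Since $J\chi>2dB$, we can fix the parameters so that, for every pair in $\mathcal P_0$, it holds for at least one path. This fixes $g$.

{\it Step 2. A pair near a hole of $K(g)$.} Let $x\in K(g)$ be closest to $p_0$. Let $y$ be at distance $\eta^E$ from $x$ on a minimizing geodesic to $p_0$. This makes sense because $p_0\notin N_0$. Then
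\begin{equation}\label{hole}
\dist(y,K(g))=\eta^E .
\end{equation}

Apply the stable version of Lemma \ref{survive}, with $\rho^{1/4}$ in place of $\rho$, to the disc given by $(*)$. Its hypothesis holds by \eqref{start}. We obtain a point
\[
x'\in K(g)\cap B(q_0,\ell_0/2)\cap Z^-(\rho^{1/4},n)
\]
on the local stable manifold of $x$. If $w\in K(g)$, then $f^{-1}w=\varphi(g^{-1}w)\in N$. So by induction, for $1\le i\le n$, the point $f^{-i}x'$ is at distance at least $\rho^{1/4}$ from $P$ and equals $g^{-i}x'\in N_0$.

Let $y_1$ be the point of the finite plaque $\Gamma^s_g(y)$ with $\pi_sy_1=\pi_sx'$. This plaque has depth at least $n_{\eta^E}$, because $y$ is $\eta^E$-close to $K(g)$. Lemma \ref{holder} gives $\dist(y_1,x')\le C\eta^{3/\theta}$.

Let $T_0\le n$ be the least integer with $\lambda^{T_0}\le\eta$. Then $L^{T_0}\le C\eta^{-1/\theta}$, so $f^{-i}y_1$ is within $\eta$ of $f^{-i}x'$ for $i\le T_0$. Hence Lemma \ref{survive}, with $2\rho$ in place of $\rho$, applies to the disc of radius $\eta$ around $y_1$ in $\Gamma^s_g(y)$. It gives a point $y'\in Z^-$ in this disc. Now $\{y,y'\}$ is a complete $s$-pair for $g$, and $\dist(x',y')\le2\eta$. Since the backward orbit of $x'$ stays in $N_0$, we also have $\tau^-(y')\ge n_{2\eta}$. Thus $(x',y')\in\mathcal P$.

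{\it Step 3. The contradiction.} Choose $(\bar x,\bar y)\in\mathcal P_0$ that is $\delta$-close to $(x',y')$. By Step 1 there are chains from $\bar x$ and from $\bar y$ with a common endpoint. By Lemma \ref{chain}, they join $\bar x$ to $\bar y$ through $4R$ complete pairs for $g$.

We have $\dist(\bar x,K(g))<\delta$. Applying Lemma \ref{shadow} $4R$ times shows that $\bar y$, and hence $y'$, is within $C\delta^{\theta^{4R}}$ of $K(g)$. One more application, to the pair $\{y',y\}$, gives
\[
\dist(y,K(g))\le C\delta^{\theta^{4R+1}}=C\eta^{2E}.
\]
For small $\eta$ this contradicts \eqref{hole}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Fix a window. The set $\{g\in\mathcal D\cap\mathcal V:K(g)=\emptyset\}$ is open. It is dense in $\mathcal D\cap\mathcal V$: for finite $r$ apply Theorem \ref{main} with $k=r$, and for $r=\infty$ apply it for every $k$, using $C^1$ openness and the density of $\mathcal D$ in $\mathcal G$. So the union of this set with $\mathcal D\setminus\overline{\mathcal V}$ is open and dense in $\mathcal D$.

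Fix the dimensions $(s,u)$, and consider all pairs $(f,\Lambda)$, where $f\in\mathcal D$ and $\Lambda$ is a proper partially hyperbolic set of $f$ with these dimensions. With the Hausdorff distance on compact sets, these pairs form a separable metrizable space. Each window with these dimensions defines the open subset $\{f\in\mathcal V,\ \Lambda\subset\operatorname{int}N_0\}$, and these subsets cover the space. So countably many windows suffice, for all $(s,u)$ together. Let $\mathcal R$ be the intersection of the corresponding open dense sets.

If $f\in\mathcal R$ had a proper bisaturated partially hyperbolic set $\Lambda$, then for one of these windows we would have $f\in\mathcal V$ and $\Lambda\subset K(f)=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary B]
We use the following result of Zhang \cite[Corollary B]{Z}: for a $C^r$ diffeomorphism with $r>1$, a partially hyperbolic set which is the support of an invariant probability absolutely continuous with respect to $m$ is bisaturated. If $\mu(\Lambda)>0$, this applies to the support of the normalized restriction $\mu|_\Lambda$. That support is a nonempty subset of $\Lambda\neq M$, contrary to Theorem A.
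\end{proof}

\begin{proof}[Proof of Corollary C]
A compact invariant set of a symplectic diffeomorphism that carries a nontrivial dominated splitting is partially hyperbolic, with $\dim E^s=\dim E^u\ge1$ \cite[Theorem 11]{BV}. Apply Corollary B to the symplectic volume.
\end{proof}

\begin{proof}[Proof of Corollary D]
We use Brin's recurrence argument \cite{Br}. Let $V$ be the interior of the given set $\Lambda$. It is open, invariant and consists of nonwandering points. So the points that are recurrent in both time directions are dense in $V$. If $x\in V$ is such a point and $y\in W^s(x)\cup W^u(x)$, then some iterate of $y$ is as close to $x$ as we like. Hence $y\in V$. By continuity of the local strong manifolds on $\Lambda$ and by invariance, $\overline V$ is bisaturated. Theorem A gives $\overline V=M$.
\end{proof}

\begin{remark}
Both strong bundles are used in the proof. It does not apply to a volume preserving map on a set that has only a dominated splitting, or only one uniform bundle, and we make no claim in those cases.
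\end{remark}

\end{document}
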